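\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Nonobtuse triangulations of polyhedra in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A tetrahedron is nonobtuse if none of its dihedral angles exceeds $\pi/2$. We prove that every polyhedron in $\RR^3$, convex or not, has a face-to-face triangulation into nonobtuse tetrahedra. The tetrahedra can be chosen to be path simplices, and the triangulation can be chosen to refine any given one.

In dimension $2$ we construct a weighted triangulation that follows a compact family of quadratic forms without changing its combinatorial type. In dimension $3$ we insert it into a decomposition of the polyhedron into curved prisms. Dimensions $4$ and higher are left open.
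\end{abstract}

\maketitle

\section{Introduction}

The hyperplanes $x_i\in\ZZ$ and $x_i-x_j\in\ZZ$ cut $\RR^d$ into a periodic triangulation of $\ZZ^d$. Each of its simplices is a {\em path simplex}: its vertices are joined by a path of $d$ mutually orthogonal edges. A path simplex is {\em nonobtuse}, that is, all its dihedral angles are at most $\pi/2$. Nonobtuse triangulations are sought in the finite element method because they guarantee the discrete maximum principle for the Laplacian, see \cite{CR,BKKS}.

In dimension $2$ they always exist \cite{BZ,BGR}, and good bounds on their size are known \cite{BMR,Bishop}. In dimension $3$ there are even acute triangulations of space and of slabs \cite{ESU}, of the cube \cite{VHZG,KPP} and of the regular octahedron \cite{KPP}. A finite point set in any dimension can be included among the vertices of a nonobtuse triangulation \cite{BCER}, but in that setting no faces are prescribed. If the face-to-face condition is dropped, then every tetrahedron can be cut into path simplices; this is Lenhard's answer \cite{Lenhard} to the three-dimensional case of a question of Hadwiger \cite{Hadwiger}. Such dissections need not agree on a common face of two tetrahedra. To our knowledge it has remained open whether every polyhedron in $\RR^3$ has a face-to-face nonobtuse triangulation. We refer to \cite{BKKS,KPP} for the background of this problem.

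In this paper we answer the question affirmatively, for every finite complex glued from Euclidean tetrahedra (Theorem \ref{thm:main}).

Our construction loosely resembles a device used by Dutour Sikiri\'c and Garber for periodic triangulations \cite[Lemma 2.8 and Section 7]{DG}. They assign heights to the vertices of a tiling by one global rule, so that all tiles are refined compatibly, and they apply this to prisms in order to raise the dimension of a triangulation. We also pass from one dimension to the next through prisms and global heights. In our case the quadratic form varies from prism to prism, and the heights serve to make the feet of perpendiculars agree on common faces. The centers defined by such heights are classical in the theory of weighted Delaunay triangulations, see \cite{Glickenstein}. It is also well known that interior centers give path simplices by barycentric subdivision; see \cite{BCER,VHGZR} for the case of circumcenters.

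In Section \ref{sec:general} we introduce centered complexes and two operations on them. In Section \ref{sec:tools} we collect the tools needed to replace curved cells by straight ones.

In Section \ref{sec:2dim} we construct centered triangulations of a triangle that depend continuously on its shape, and whose restriction to a side depends only on the length of that side.

In Section \ref{sec:prisms} we decompose a three-dimensional complex into balls and curved prisms. The prisms form columns running from one ball to another, except near certain curves. Confining the irregularity of a mesh to curves is reminiscent of the cubulations of Cooper and Thurston \cite{CT}. In Section \ref{sec:3dim} we combine the two constructions and prove the main theorem.

In Section \ref{sec:open} we state the questions that our method does not answer.

\section{General properties of centered complexes}\label{sec:general}

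\begin{definition}
A {\em Euclidean complex} is a finite simplicial complex $K$ with a Euclidean metric on each simplex, such that the metrics agree on common faces. A {\em triangulation} of $K$ is a finite face-to-face subdivision of $K$ into simplices, each of which is a straight simplex in a simplex of $K$.
\end{definition}

Every compact polyhedron in $\RR^3$ is the underlying space of a Euclidean complex.

\begin{definition}
Let $P$ be a convex polytope with a real {\em weight} $w_v$ at each vertex $v$. A {\em center} of $P$ is a point $p_P\in\aff P$ such that $|p_P-v|^2-w_v$ has the same value $\mu(P)$ for all vertices $v$.

The polytope is {\em centered} if each nonempty face, including $P$, has a center in its relative interior. A complex is {\em centered} if one assignment of weights to its vertices makes all its cells centered.
\end{definition}

A center exists exactly when the heights $|v|^2-w_v$ are the values of an affine function, and then it is unique. In particular every simplex has one. The orthogonal projection of $p_P$ to the affine hull of a face $F$ is $p_F$, and
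\begin{equation}\label{eq:pyth}
\mu(P)-\mu(F)=|p_P-p_F|^2 .
\end{equation}
Whenever we multiply lengths by $\lambda$, we multiply weights by $\lambda^2$.

A right prism of height $h$ over a centered polytope is centered if both bases carry the same weights. Indeed, its face over $G$ has its center at mid-height above $p_G$, with $\mu=\mu(G)+h^2/4$.

\begin{proposition}\label{prop:path}
The barycentric subdivision of a centered complex, taken at the centers, is a face-to-face triangulation into path simplices. Path simplices are nonobtuse.
\end{proposition}

\begin{proof}
For a chain of faces $F_0\subset\dots\subset F_d$, the vector $u_i=p_{F_i}-p_{F_{i-1}}$ is parallel to $F_i$ and orthogonal to $F_{i-1}$. So the $u_i$ are mutually orthogonal. The simplex of the chain is
\begin{equation}\label{eq:path}
\Big\{p_{F_0}+\sum t_iu_i \ :\ 1\ge t_1\ge\dots\ge t_d\ge0\Big\}.
\end{equation}
The gradients of the $t_i$ are mutually orthogonal, so the inner normals of any two facets have nonpositive scalar product.
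\end{proof}

Let $P$ be centered, of dimension at most $3$. Let $\mathcal S$ be a set of faces of positive dimension such that every face containing a member of $\mathcal S$ is in $\mathcal S$. To {\em star} $\mathcal S$ with parameter $\kappa>0$ is to perform the stellar subdivisions at the points $p_F$, $F\in\mathcal S$, in order of decreasing dimension, and to give $p_F$ the weight
\begin{equation}\label{eq:weight}
-\mu(F)+\kappa^{4-\dim F}.
\end{equation}
This rule depends only on $F$, so it is compatible on adjacent polytopes.

\begin{lemma}\label{lem:star}
For all sufficiently small $\kappa$, starring gives a centered subdivision of $P$. One $\kappa$ can be used for a compact family of centered polytopes of a fixed combinatorial type.
\end{lemma}

\begin{proof}
Every cell of the subdivision, of any dimension, has the form $\conv(G,p_{F_1},\dots,p_{F_k})$ for a chain $F_0\subsetneq\dots\subsetneq F_k$ with $F_1,\dots,F_k\in\mathcal S$. Here $G=F_0$ if $F_0\notin\mathcal S$, and $G=\{p_{F_0}\}$ otherwise. Put $\varepsilon_i=\kappa^{4-\dim F_i}$ if $F_i\in\mathcal S$, and $\varepsilon_i=0$ otherwise. Define
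\[
u_i=p_{F_i}-p_{F_{i-1}},\qquad t_i=1-\frac{\varepsilon_i-\varepsilon_{i-1}}{2|u_i|^2},\qquad q=p_{F_0}+\sum_{i=1}^k t_iu_i .
\]
The quantity
\[
\sum_{i\le j}(1-t_i)^2|u_i|^2+\sum_{i>j}t_i^2|u_i|^2+\mu(F_j)-\varepsilon_j
\]
equals $|q-v|^2-w_v$ for the vertices $v$ of $G$ when $j=0$, and for $v=p_{F_j}$ when $j\ge1$. By \eqref{eq:pyth} it does not depend on $j$, so $q$ is the center of the cell.

As $\kappa\to0$, the number $1-t_i$ is positive and of exact order $\kappa^{4-\dim F_i}$, uniformly in a compact family. Hence $1>t_1>\dots>t_k>0$ for small $\kappa$. Then $q$ is a convex combination of $p_{F_0},\dots,p_{F_k}$ with positive coefficients, and lies in the relative interior of the cell.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $G$ be a centered polytope. Let $o\notin\aff G$ be a point with weight $w_o$, and let $o'$ be its orthogonal projection to $\aff G$. Then $\conv(G,o)$ has the center $p_G+s(o-o')$, where
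\[
s=\frac{|o-p_G|^2-w_o-\mu(G)}{2|o-o'|^2}.
\]
This center is in the relative interior if $0<s<1$ and the point $z=p_G+\frac{s}{1-s}(p_G-o')$ is in the relative interior of $G$.
\end{lemma}

\begin{proof}
The condition for a center is $\mu(G)+s^2|o-o'|^2=|p_G-o'|^2+(1-s)^2|o-o'|^2-w_o$, which gives $s$. The center equals $so+(1-s)z$.
\end{proof}

\section{Approximation tools}\label{sec:tools}

\subsection{Perturbation}\label{ss:perturb}
The center of a nondegenerate simplex depends continuously on its vertices and weights. Consider a compact family of centered simplices. Every weighted simplex close enough to a member of the family is then centered and has the same orientation as that member. Moreover, the barycentric coordinates of the centers of its faces are bounded below by a positive constant.

\subsection{Testing the face-to-face property}
We will define triangulations by giving an abstract complex and positions for its vertices. The following standard degree argument reduces their verification to orientations.

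\begin{lemma}\label{lem:degree}
Let a finite simplicial complex $T$ be identified with a $d$-simplex $\sigma\subset\RR^d$ by a homeomorphism under which the faces of $\sigma$ are subcomplexes. Let $H\colon T\to\RR^d$ be affine on each simplex of $T$, and injective and orientation preserving on each $d$-simplex. Suppose that $H$ maps each face of $\sigma$ into its affine hull. Then $H$ is a homeomorphism onto $\sigma$ that preserves every face.
\end{lemma}

\begin{proof}
The linear homotopy from the identification to $H$ keeps $\partial\sigma$ in the union of the facet hyperplanes. All orientations are positive, so a generic point has one preimage if it is in $\sigma$ and none otherwise. Thus $H(T)=\sigma$.

The fibers of $H$ are finite. Counting preimages of generic points shows that the local degree of $H$ is positive at each interior point, so $H$ is open there. Therefore the interior is mapped into the interior. It is mapped injectively, since otherwise an open set would be covered twice.

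Every $(d-1)$-simplex in a facet belongs to a $d$-simplex, which is mapped to the inner side of that facet. So the restriction of $H$ to the facet satisfies the hypotheses, and we conclude by induction on $d$.
\end{proof}

\subsection{Orthogonal coordinates}\label{ss:layer}
Let $t$ be a smooth function without critical points on a compact region. Suppose that the region is bounded by the levels $t=0$ and $t=1$ and by walls tangent to $\nabla t$. The flow of $\nabla t/|\nabla t|^2$ identifies the region with $\{t=0\}\times[0,1]$, and the two factors are orthogonal at every point. We call such a region a {\em layer}.

\subsection{Subdivision of edges}
We fix increasing diffeomorphisms $f_\ell\colon[0,1]\to[0,\ell]$, depending smoothly on $\ell>0$, such that
\[
f_\ell(1-s)=\ell-f_\ell(s),\qquad f_\ell(s)=s\ \text{ for $s$ near $0$},
\]
where the neighborhood of $0$ is locally uniform in $\ell$. Locally in $\ell$ one can take $f_\ell'=1+(\ell-1)\beta$, with $\beta$ a symmetric bump function on $(0,1)$ of integral $1$ and maximum close to $1$. The conditions are convex, so a partition of unity in $\ell$ gives the whole family.

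\section{Centered triangulations in dimension 2}\label{sec:2dim}

Let $\Delta=\conv(0,e_1,e_2)\subset\RR^2$. A positive definite quadratic form $g$ makes $\Delta$ a Euclidean triangle $(\Delta,g)$.

\begin{theorem}\label{thm:2dim}
Let $\mathcal G$ be a compact set of positive definite forms. There are an integer $N$ and centered triangulations $M(g)$ of $(\Delta,g)$, $g\in\mathcal G$, with the following properties.

(i) All $M(g)$ realize the same abstract complex, and the vertices and weights depend continuously on $g$.

(ii) The vertices on a side of length $\ell$ have weight $0$ and lie at distances $f_\ell(j/N)$, $0\le j\le N$, from either end.
\end{theorem}

\begin{proof}
We cover the triangle, except for a disc, by orthogonal coordinate patches and then discretize them. Let $\eta>0$ be a rational number, sufficiently small in terms of $\mathcal G$. In particular $f_\ell(s)=s$ on $[0,\eta]$ for all side lengths that occur. We use the same cutoff functions for all $g$, so all patches depend continuously on $g$ in the $C^1$ topology.

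{\em Corners.} At a vertex with angle $\gamma$, take polar coordinates $(\rho,\phi)$ in which one side is $\phi=0$, and put $x=\rho\cos\phi$, $y=\rho\sin\phi$. Let $m=\pi/\gamma>1$. Let $k(s)$ be a smooth nondecreasing function, equal to $1$ near $s=0$ and to $m$ for $s\ge\eta$. In the infinite wedge $W=\{0\le\phi\le\gamma/4\}$ consider the curves
\[
L_s:\quad \rho=s\,\big(\cos (k(s)\phi)\big)^{-1/k(s)}=s\exp\int_0^\phi\tan(k(s)\psi)\,d\psi .
\]
Since $k\phi\le\pi/4$ and $\partial\rho/\partial s>0$, they are the level curves of a smooth function $s$ on $W$. Near the apex $s=x$.

The vector $\nabla s$ makes the angle $(1-k)\phi\in(-\pi/4,0]$ with the $x$-axis. Thus the side $\phi=0$ is a gradient line. Every other gradient line enters $W$ transversally through the ray $\phi=\gamma/4$ and continues as the graph of a positive nonincreasing function of $x$. Label each gradient line by the value $b$ of $s$ at its entry point, with $b=0$ on the side. Near the apex $b=y\cot(\gamma/4)$. Hence $(s,b)$ are smooth orthogonal coordinates identifying $W$ with $\{0\le b\le s\}$.

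Take the part $0\le b\le s\le\eta$ together with its mirror image in the ray $\phi=\gamma/4$. Parametrize this union by $[0,\eta]^2$, so that exchanging the coordinates corresponds to the reflection. The parametrization is smooth and orthogonal on each side of the diagonal. This {\em corner square} and its mirror image in the bisector $\phi=\gamma/2$ fill a neighborhood of the vertex.

Consider the curve
\begin{equation}\label{eq:hyperbola}
\rho^m\sin m\phi=\eta^m,\qquad 0<\phi<\gamma .
\end{equation}
Its part in $W$ is the gradient line $b=\eta$. Its part with $\gamma/4\le\phi\le\gamma/2$ is the mirror image of $L_\eta$, which is a side of the corner square. The curve is symmetric in the bisector. It is convex, because its tangent has direction $(1-m)\phi$.

{\em Sides.} Place a side of length $\ell$ on the $x$-axis. From its two ends come two families of gradient lines $y=y_1(x,b)$ and $y=y_2(x,b)$, $0\le b\le\eta$, of height $O(\eta)$. Join them over the middle third of the side by the graphs of $(1-\chi(x))y_1+\chi(x)y_2$, where $\chi$ is a cutoff function. This expression has positive derivative in $b$. We obtain a foliation of a strip between the two curves $L_\eta$, orthogonal to both. Label its orthogonal trajectory through the point $x=f_\ell(a)$ of the side by $a\in[\eta,1-\eta]$. Then $(a,b)$ are orthogonal coordinates on the strip, and they match those of the corner squares.

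{\em Interior.} The six corner squares and the three strips form a collar of $\partial\Delta$. Its inner boundary $\Gamma$ is a smooth curve within $O(\eta)$ of $\partial\Delta$. It consists of arcs of the three curves \eqref{eq:hyperbola} and of three connecting graphs. The latter have slope $O(\eta)$, by the convexity of \eqref{eq:hyperbola} and the bound on the height. The incenter lies on the convex side of each curve \eqref{eq:hyperbola}, so it is strictly on the inner side of every tangent to $\Gamma$.

Thus $\Gamma$ has an equation $\rho=R(\theta)$ in polar coordinates about the incenter. Let $\rho_0$ be half the inradius. The curves $\rho=(1-t)R(\theta)+t\rho_0$ are the levels of a layer. By Section \ref{ss:layer}, the piecewise smooth parametrization of $\Gamma$ coming from the collar extends to orthogonal coordinates on this annulus.

{\em Discretization.} Take $N$ with $\eta N\in\ZZ$, and cut all patches into coordinate squares of side $1/N$. Give the grid points weight $0$. Choose a diagonal in each small square, following the diagonal of a corner square where there is one.

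As $N\to\infty$, the images of the four vertices of a small square, scaled by $N$, are within $o(1)$ of the vertices of a rectangle or of a kite. The kite is made of two mirror right triangles whose common hypotenuse is the chosen diagonal. These quadrilaterals range over a compact family, and the error is uniform in $g$. Each of them is centered, with center at the midpoint of the chosen diagonal.

Fix $\kappa$ by Lemma \ref{lem:star} for starring these quadrilaterals, but not their edges. Cut each actual quadrilateral into four triangles at the midpoint of its chosen diagonal. If that diagonal has length $2c$, give the midpoint the weight $-c^2+\kappa^2/N^2$. By Section \ref{ss:perturb}, for large $N$ all these triangles are centered and positively oriented.

Finally, join the grid points on the circle $\rho=\rho_0$ to the incenter, with weight $0$. For large $N$ this gives acute isosceles triangles, which are centered. By Lemma \ref{lem:degree} we have a triangulation, and (i) and (ii) hold by construction.
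\end{proof}

\section{Decomposition into prisms in dimension 3}\label{sec:prisms}

Let $K$ be a Euclidean complex all of whose maximal simplices are tetrahedra.

\begin{definition}
A {\em prism complex} is a finite regular cell complex whose $3$-cells are copies of $\Delta\times[0,1]$, glued along faces by affine maps. Common bases are glued by the identity of $\Delta$. Every prism and every edge has a type, $A$ or $B$. The base edges of a prism have the type of the prism, and its lateral edges have the other type.

The {\em tilt} of a smooth embedding $\Phi\colon\Delta\times[0,1]\to\RR^3$ at a point is the angle between $\partial_t\Phi$ and the normal line of the surface $\Phi(\Delta\times\{t\})$. The embedding is {\em orthogonal} if its tilt is zero everywhere.
\end{definition}

\begin{theorem}\label{thm:prisms}
Let $X$ be obtained from $K$ by removing suitable small open balls, one around each vertex and one inside each tetrahedron. There are a prism complex $Y$ and homeomorphisms $\Phi_\alpha\colon Y\to X$, $0<\alpha\le\alpha_0$, with the following properties.

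(i) Each prism is smoothly embedded in a tetrahedron of $K$. The faces of $K$ correspond to subcomplexes, and the boundary spheres of the balls to unions of bases of $A$-prisms.

(ii) On each $B$-prism, $\Phi_\alpha$ is orthogonal.

(iii) On each $A$-prism, $\Phi_\alpha$ converges in $C^1$ to an orthogonal embedding as $\alpha\to0$.
\end{theorem}

The $B$-prisms will come from the following planar figure. Let
\[
S=\{(x,y)\in[0,1]^2 : x^2+(y-1)^2\ge1\}.
\]
It is bounded by a bottom side, a right side and a quarter circle $Q$, and it has cusps at $(0,0)$ and $(1,1)$. Let $\Lambda$ be a smooth arc in $\{\frac12\le x\le1,\ y\ge1\}$ that leaves $(1,1)$ along the line $y=1$, turns upward, and follows the line $x=\frac12$ for $2\le y\le3$. Let $D$ be the region bounded by $x=0$, $Q$, $\Lambda$ and $y=3$. Its four angles are right.

\begin{lemma}\label{lem:model}
(i) The region $D$ is a layer for a function $t$ with $t=0$ on $x=0$, $t=1$ on $\Lambda$, and $t=2x$ near $y=3$.

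(ii) For small $\alpha>0$ there are embeddings $E_\alpha\colon D\to D$, converging in $C^1$ to the identity, that fix the points of $x=0$, of $\Lambda$ and of $y\ge2$. The closure $S_\alpha$ of $(D\cup S)\setminus E_\alpha(D)$ is the image of a diffeomorphism $\psi_\alpha\colon\Delta\to S_\alpha$, which parametrizes the two straight sides linearly and the side $E_\alpha(Q)$ by $t\circ E_\alpha^{-1}$.
\end{lemma}

\begin{proof}
(i) Map $D$ conformally onto a rectangle $[0,1]\times[0,c]$, corners to corners, with $x=0$ going to the left side. The map is a diffeomorphism up to the boundary. Along the sides this is the Kellogg--Warschawski theorem \cite[Theorems 3.5 and 3.6]{Pommerenke}. At the corners, where segments and circular arcs meet at right angles, it follows by reflection.

The real part $t_0$ has all the required properties except the last. Near $y=3$ we have $\partial t_0/\partial x>0$. So we can take $t=(1-\chi(y))t_0+2x\chi(y)$, with $\chi$ a cutoff supported near $y=3$.

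(ii) Extend the unit normal of $Q$ pointing into $D$ to a smooth vector field $\nu$ that vanishes for $y\ge2$. Put $E_\alpha=\mathrm{id}+\alpha t(1-t)\nu$. For small $\alpha$ this is an embedding that moves $Q$ into $D$ and opens both cusps to positive angles. So $S_\alpha$ is a triangle with smooth sides and angles in $(0,\pi)$, and is diffeomorphic to $\Delta$. The parametrizations of the sides can be prescribed, because an increasing diffeomorphism of one side of $\Delta$ extends to a diffeomorphism of $\Delta$ fixing the other two sides pointwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prisms}]
We sweep $K$ by surfaces $\Sigma_0,\dots,\Sigma_5$. We work in one tetrahedron $\sigma$, with constants common to all tetrahedra, and each constant is small in terms of the earlier ones. The trace of the construction on a face of $\sigma$ will depend only on that face.

{\em Step 1: vertices.} Let $\Sigma_0$ consist of the spheres of a small radius $r$ around the vertices. Let $v$ be a vertex. Define a smooth function $R$ on the unit directions at $v$ as follows. If a direction makes a small angle $\psi$ with an edge of length $2L$, put
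\[
R=2r(1-\chi(\psi))+\chi(\psi)\frac{L-\eta}{\cos\psi}.
\]
Here $\chi$ is a cutoff equal to $1$ near $0$, with small support, and $\eta>0$ is chosen after $\chi$. In all other directions put $R=2r$.

The radial graphs $\rho=(1-t)r+tR$ around $v$ are the levels of a layer. Near a face of $\sigma$ they are symmetric in the plane of that face, so the gradient is tangent to the faces and edges of $\sigma$. Let $\Sigma_1$ be the union of the levels $t=1$. It crosses each edge in two flat discs orthogonal to the edge, at distance $\eta$ from the midpoint. For small $\eta$ these discs have radius greater than $4\eta$. The outer parallel surfaces of $\Sigma_1$ up to distance $\eta/2$ are then embedded and disjoint.

{\em Step 2: edges.} Near each flat disc use cylindrical coordinates. Let $\eta x$ be the distance from the disc toward the midpoint, let $\eta(1+y)$ be the distance from the edge, and let $\theta$ be the angle around the edge. The perpendicular bisector plane of the edge is $x=1$. We attach three pieces:
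\begin{itemize}
\item the {\em edge core} $0\le x\le1$, $-1\le y\le0$, which is a layer for the function $x$;
\item the {\em ring} $(x,y)\in S$;
\item the region $(x,y)\in D$, with the function $t$ of Lemma \ref{lem:model}.
\end{itemize}
Continue the last function over the rest of $\Sigma_1$ as $2/\eta$ times the distance from $\Sigma_1$. We obtain a layer over the part of $\Sigma_1$ outside the cores. Its flow preserves $\theta$ near the rings.

The pieces from the two ends of the edge meet along $x=1$. Since $\Lambda$ starts along $y=1$, the levels $t=1$ join into a smooth surface $\Sigma_2$. In $\sigma$ it consists of four hexagons, one for each vertex, glued along six arcs, one for each edge. So it is a sphere with four holes. It avoids the edges and meets each triangular face in one closed curve. Its natural continuation across a face is locally symmetric in the plane of that face.

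{\em Step 3: flattening.} Let $u$ be the outward signed distance from this continuation of $\Sigma_2$. Near a face $F$, let $z$ be the distance to the plane of $F$, and let $\pi_F$ be the orthogonal projection to that plane. By symmetry, $u\circ\pi_F-u$ is $O(z^2)$ and its gradient is $O(z)$. Fix a small $\varepsilon>0$, then a much smaller $\delta>0$, and put
\[
u'=u+\chi(z/\delta)(u\circ\pi_F-u)
\]
near each face. Here $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and $u'=u$ elsewhere. Then $u'-u=O(\delta)$ in $C^1$.

The surfaces $(1-t)u+tu'=t\varepsilon$ are therefore the levels of a layer, with $t=u/(\varepsilon+u-u')$. Its gradient is tangent to the faces by symmetry. On a face, $\varepsilon t$ is the distance from the curve $\Sigma_2\cap F$. The last level $\Sigma_3=\{u'=\varepsilon\}$ is, for $z\le\delta$, the right cylinder over a smooth closed curve $C_F\subset F$.

{\em Step 4: faces.} The curve $C_F$ bounds a disc in $F$, which is the part of $F$ not yet swept. Take a small $\zeta>0$. Near $C_F$, let $\zeta x$ be the distance from the cylinder toward the disc, let $\zeta y=z$, and let $\theta$ be the arc length parameter of the nearest point of $C_F$. The metric has the form
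\begin{equation}\label{eq:ring}
\zeta^2(dx^2+dy^2)+J^2d\theta^2
\end{equation}
with a positive function $J$, just as for the cylindrical coordinates of Step 2.

Again we attach the ring $(x,y)\in S$, and the layer given by $D$ and continued by parallel surfaces up to distance $\zeta/2$. Over the part of the disc inside the curve $x=1$ we attach the {\em face core} $0\le y\le1$, which is a layer for the function $y$. The tops of the face cores and the level $t=1$ join into a smooth sphere $\Sigma_4$ in the interior of $\sigma$.

{\em Step 5: interior.} By Alexander's theorem \cite[Theorem 1.1]{Hatcher}, a smoothly embedded sphere in $\RR^3$ bounds a smooth ball. Hence the region between $\Sigma_4$ and a small round sphere $\Sigma_5$ inside it is diffeomorphic to $S^2\times[0,1]$. The second coordinate makes it a layer.

{\em Step 6: prisms.} We triangulate the surfaces by smoothly parametrized triangles whose parametrizations agree on common edges. We use the fact that such a triangulation of the boundary of a disc or curvilinear polygon extends to its interior.

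First triangulate the arcs that bound the hexagons of $\Sigma_2$, once for all of $K$. Extend over the hexagons, and transport by the flows back to $\Sigma_1$ and forward to $\Sigma_3$ and $\Sigma_4$. This triangulates the circular arcs in the bases of the edge cores, and the boundaries of the tops of the face cores. Extend over these bases and tops. In doing so, treat the radial segments in faces of $K$ first, use the same extension for the two cores of an edge, and use the same extension for all cores on a face. Finally transport to $\Sigma_0$ and $\Sigma_5$.

By Section \ref{ss:layer}, the triangles sweep out orthogonal prisms in all layers, including the cores. These are the $A$-prisms. They meet face-to-face with matching parametrizations. Along each ring they induce a subdivision of the range of $\theta$ into parametrized arcs $\theta(s)$, $s\in[0,1]$. It is the same on the wall of the core and on the wall given by $Q$, because the flow preserves $\theta$ there.

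Now compose the $A$-prisms of Steps 2 and 4, other than the cores, with $E_\alpha$ acting on $(x,y)$ and extended by the identity. This gives (iii), and the rings acquire the cross-section $S_\alpha$. Cut them into the $B$-prisms
\[
\Delta\times[0,1]\ni(\xi,s)\longmapsto\big((x,y),\theta\big)=\big(\psi_\alpha(\xi),\theta(s)\big).
\]
These are orthogonal by \eqref{eq:ring}. By the choice of $\psi_\alpha$, two lateral faces of each match those of the adjacent $A$-prisms. The third lies in a bisector plane or in a face of $K$, where it matches any other $B$-prism adjacent to it. On the rings, edges in the direction of $\theta$ have type $A$ and the others have type $B$, as required.
\end{proof}

\section{Nonobtuse triangulations in dimension 3}\label{sec:3dim}

\begin{theorem}\label{thm:centered}
Every Euclidean complex of dimension at most $3$ has a centered triangulation.
\end{theorem}

\begin{proof}
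By attaching tetrahedra we may assume that all maximal simplices are tetrahedra. Take $Y$ and $\Phi_\alpha$ from Theorem \ref{thm:prisms}. At a point of a prism, let $g$ be the quadratic form induced by $D\Phi_\alpha$ on the plane of $\Delta$, and let $\ell=|\partial_t\Phi_\alpha|$. The $B$-prisms degenerate as $\alpha\to0$, so we must first find a tolerance for the tilt that does not depend on them.

{\em Step 1: models of type $A$.} For small $\alpha$, the values of $g$ on the $A$-prisms lie in a fixed compact set $\mathcal G_A$ of positive definite forms, and those of $\ell$ in a fixed compact subset of $(0,\infty)$. Theorem \ref{thm:2dim} gives $N_A$ and $M_A(g)$. Let $I\subset(0,\infty)$ be a compact interval containing $f_\ell'(s)/N_A$ for all these $\ell$ and all $s\in[0,1]$.

An {\em $A$-model} is a straight, possibly oblique, prism over a weighted triangle of some $M_A(g)$, with the same weights on both bases and with lateral edges of length $h\in I$. Some of its lateral faces may be {\em marked}. A marked face is required to be a rectangle with zero weights.

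Subdivide an $A$-model by stellar subdivisions of the prism and of its unmarked lateral faces. The new vertex in the face $G\times[0,1]$ is $(p_G,\frac12)$, and its weight is
\begin{equation}\label{eq:Aweight}
-\mu(G)-h^2/4+\kappa^{3-\dim G}.
\end{equation}
The $3$-cells obtained are tetrahedra and pyramids over marked faces. If the tilt is zero, this is starring as in \eqref{eq:weight}. So we can fix $\kappa$ such that the subdivision is centered for all models of tilt zero.

The center of every cell depends continuously on the model. For the pyramids this follows from Lemma \ref{lem:cone}, since their bases remain rectangles. By compactness there is $\tau>0$ such that the subdivision is centered for all $A$-models of tilt at most $\tau$.

{\em Step 2: models of type $B$.} Fix $\alpha$ such that $\Phi=\Phi_\alpha$ has tilt at most $\tau$ on all $A$-prisms. Apply Theorem \ref{thm:2dim} to the compact set of forms $g$ on the $B$-prisms. This gives $N_B$ and $M_B(g)$. A {\em $B$-model} is a right prism over a weighted triangle of some $M_B(g)$, with the same weights on both bases. It is centered.

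{\em Step 3: subdivision.} Let $n$ be a large integer. Cut every edge of $Y$ of type $A$ into $nN_B$ equal parts, and every edge of type $B$ into $nN_A$ equal parts. Extend this to the bases by the three families of lines parallel to the sides, and to the prisms by taking products. We call the resulting $3$-cells {\em blocks}. The base of a block is a translate of $\pm\Delta$, scaled by $1/(nN_B)$ for type $A$ and by $1/(nN_A)$ for type $B$.

Subdivide each block combinatorially as a product. In a block of type $A$ use $M_A(g)$ on the base, and divide the lateral interval at the fractions $f_\ell(j/N_B)/\ell$. In a block of type $B$ use $M_B(g)$ and the fractions $f_\ell(j/N_A)/\ell$. A vertex receives the weight of its projection to the base, scaled with the base. To place and weight a vertex, evaluate $g$ and $\ell$ at the barycenter of the smallest face of the block that contains it.

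These rules agree on common faces. On a common base, $g$ is determined by the restriction of $\Phi$ to that base. On lateral faces and on edges, Theorem \ref{thm:2dim}(ii) shows that all weights vanish. It also shows that there a direction of type $A$ is always divided at the fractions $f_c(j/N_A)/c$, and a direction of type $B$ at the fractions $f_c(j/N_B)/c$, where $c$ is the speed of $\Phi$ in that direction.

We have an abstract subdivision of $Y$ into {\em small prisms}. Send its vertices to $K$ by $\Phi$, and mark the lateral faces of all small prisms of type $B$.

A block has diameter $O(1/n)$, and $D\Phi$ is uniformly continuous on each prism of $Y$. Freeze $g$ and $\ell$ at the barycenter of a block, and replace $\Phi$ by its affine approximation there. This changes the positions of the vertices in the block by $o(1/n)$ and their weights by $o(1/n^2)$, uniformly as $n\to\infty$.

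After freezing and scaling by $nN_B$, a small prism of type $A$ has a triangle of $M_A(g)$ as its base. Its lateral edges have length
\[
\frac{N_B}{N_A}\Big(f_\ell\Big(\frac{j+1}{N_B}\Big)-f_\ell\Big(\frac{j}{N_B}\Big)\Big)\in I .
\]
Its marked faces lie in $B$-prisms, where $\Phi$ is orthogonal, so they have zero weights and are rectangles up to $o(1)$. By compactness, the scaled small prism is within $o(1)$ of an $A$-model of tilt at most $\tau$. In the same way, a small prism of type $B$ scaled by $nN_A$ is within $o(1)$ of a $B$-model from a compact family.

From now on we rescale the models by $1/N_B$ and $1/N_A$ respectively, so that all of them approximate small prisms scaled by $n$.

{\em Step 4: starring.} Subdivide the $A$-models as in Step 1. The cells that are not yet simplices are the pyramids, the $B$-models and the marked rectangles. They form compact families of centered polytopes, independent of $n$. Star all of them with one parameter $\kappa'$ given by Lemma \ref{lem:star}. Every model is now triangulated by centered simplices from a compact family independent of $n$.

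Perform the same subdivisions on the small prisms. To place the new vertex of a cell, choose the model of one small prism containing the cell. Write the model vertex as an affine combination of the vertices of the model cell, and use the same combination of the actual vertices. Take its weight from the model, divided by $n^2$. In particular a new vertex lies in the affine hull of every face of $K$ containing its cell.

The positions of the new vertices and the weights \eqref{eq:weight} and \eqref{eq:Aweight} are continuous functions of the cell concerned. Two models of the same cell agree up to $o(1)$. Hence, after scaling by $n$, every resulting simplex is within $o(1)$ of its model. By Section \ref{ss:perturb}, for large $n$ all simplices are centered and all tetrahedra have the orientation given by $\Phi$.

{\em Step 5: the balls.} Consider a removed ball with center $o$ and radius $r$. Its boundary corresponds to a union of bases of small prisms. These were not subdivided in Step 4, so their vertices lie on the sphere. Cone them to $o$, and put $w_o=(1-2s_0)r^2$ with $0<s_0<1$.

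Let $G$ be a vertex, edge or triangle of this boundary, and use the notation of Lemma \ref{lem:cone}. The point $o'$ is the circumcenter of $G$. Since $nG$ ranges over a compact family of nondegenerate shapes, we have $|p_G-o'|\le C/n$ and $\mu(G)=O(1/n^2)$. Therefore $s\to s_0$ uniformly as $n\to\infty$. If $\dim G>0$, then $p_G$ is at distance at least $c/n$ from the relative boundary of $G$. The constants $c,C>0$ do not depend on $n$ or $s_0$.

Choose $s_0$ with $Cs_0/(1-s_0)<c$. By Lemma \ref{lem:cone}, all cones are centered for large $n$. The planes of the boundary triangles approach tangent planes of the sphere. So $o$ and the tetrahedron already attached to such a triangle are on opposite sides of it, and the cones are positively oriented.

We now have an abstract triangulation of $K$ with a position for each vertex. Lemma \ref{lem:degree} applies in every tetrahedron of $K$. Thus the straight simplices form a triangulation of $K$, and it is centered.
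\end{proof}

\begin{theorem}\label{thm:main}
Every Euclidean complex of dimension at most $3$ has a face-to-face triangulation into path simplices. In particular, every compact polyhedron in $\RR^3$ has a nonobtuse triangulation, and it can be chosen to refine any given triangulation.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:path} to the triangulation of Theorem \ref{thm:centered}.
\end{proof}

The first statement below is the form needed for finite elements. The second returns to the setting of \cite{DG}, with new vertices allowed.

\begin{corollary}
(i) Every compact polyhedron in $\RR^3$ has arbitrarily fine nonobtuse triangulations whose simplices belong to one finite set of similarity classes.

(ii) Let $\mathcal T$ be a periodic triangulation of $\ZZ^3$ and let $q$ be a positive definite quadratic form. Then $\mathcal T$ has a $\ZZ^3$-periodic face-to-face refinement into path simplices with respect to $q$.
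\end{corollary}

\begin{proof}
(i) Cut each simplex \eqref{eq:path} by the hyperplanes $t_i\in\frac1k\ZZ$ and $t_i-t_j\in\frac1k\ZZ$. Each piece is a path simplex with edge vectors $u_i/k$ in some order. The cuts agree on common faces, since the vertices are ordered by the dimensions of the faces whose centers they are.

(ii) After two barycentric subdivisions, $\mathcal T/\ZZ^3$ is a Euclidean complex for the metric $q$. Apply Theorem \ref{thm:main} and lift the result to $\RR^3$.
\end{proof}

\section{Open problems}\label{sec:open}

\subsection{Higher dimensions}
Does every Euclidean complex of dimension $d\ge4$ have a centered triangulation? Our cores are prisms because an edge has dimension $1$ and a triangle has codimension $1$. In dimension $4$, the core of a triangle would be a product of two $2$-dimensional pieces. One would need a version of Theorem \ref{thm:2dim} for tetrahedra that is compatible with such products.

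\subsection{Acute triangulations}
Path tetrahedra have right dihedral angles, and a barycentric subdivision has interior edges that lie in exactly four tetrahedra. So no perturbation makes our triangulations acute. The existence problem for acute triangulations of polyhedra studied in \cite{KPP} is not settled here.

\subsection{Number of simplices}
The proof uses compactness several times and gives no explicit bound. How many nonobtuse tetrahedra are needed for a polyhedron, in terms of the number and the shapes of the tetrahedra in a given triangulation? In the plane there are polynomial bounds that do not involve the shapes at all \cite{BMR,Bishop}.

\end{document}
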